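\documentclass[12pt,a4paper]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsthm,amssymb,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lg}{\log\tfrac1\delta}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Squaring Plane Sets with Logarithmically Small Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Laczkovich's solution of Tarski's Circle Squaring Problem extends to bounded plane sets whose boundaries have upper Minkowski dimension less than~$2$. The measurable, Borel and Jordan measurable versions of his theorem all keep this hypothesis.

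We show that it can be weakened exponentially. If two bounded plane sets have the same positive area, and the $\delta$-neighbourhoods of their boundaries have area $O((\log\frac1\delta)^{-\alpha})$ for some $\alpha>0$, then the sets are equidecomposable by rigid motions. The pieces satisfy a bound of the same form, so they are Jordan measurable, and they are Borel if the two sets are. The motions come from a finitely generated group that depends only on~$\alpha$. We prove that no countable group of isometries suffices under any weaker bound, and that the threshold for groups with $d$ independent rotations is $\alpha=1/d$.
\end{abstract}

\maketitle

\section{Introduction}

Two sets are \emph{equidecomposable} if the first can be split into finitely many pieces whose images under suitable isometries partition the second. They are \emph{$\Gamma$-equidecomposable} if the isometries can be taken from the group~$\Gamma$. In 1925, Tarski~\cite{Tarski} asked whether a disk is equidecomposable to a square. Laczkovich~\cite{L90} proved that it is, and soon afterwards showed that all one needs to know about the two sets, apart from their areas, is that their boundaries are small. Let $\lambda$ denote Lebesgue measure.

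\begin{theorem}[Laczkovich~\cite{L92}]\label{th:L}
Let $A,B\subseteq\R^k$ be bounded sets whose boundaries have upper Minkowski dimension less than~$k$. If $\lambda(A)=\lambda(B)>0$, then $A$ and $B$ are equidecomposable by translations.
\end{theorem}

The conclusion has since been strengthened several times. The pieces were made Lebesgue measurable by Grabowski, M\'ath\'e and Pikhurko~\cite{GMP17}, Borel by Marks and Unger~\cite{MU}, and Jordan measurable by M\'ath\'e, Noel and Pikhurko~\cite{MNP}. Their Borel complexity was lowered in~\cite{MNP} and again by Unger, Varadarajan and Weilacher~\cite{UVW}.

The hypothesis on the boundaries is the same in all of these papers, and the authors of~\cite{MNP} point to the difficulty of relaxing it substantially. To our knowledge, no weaker bound on the size of the boundary has been shown to suffice in the plane. Some hypothesis is needed there: Laczkovich~\cite{L03} constructed Jordan domains of equal area, with differentiable boundaries, that are not equidecomposable. This leaves a basic question in Tarski's original setting. How small must the boundary of a plane set be to guarantee that the set can be squared?

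Write $N_\delta(X)$ for the open $\delta$-neighbourhood of $X\subseteq\R^2$. The hypothesis of Theorem~\ref{th:L} says that $\lambda(N_\delta(\partial A))$ decays like a power of $\delta$. We replace this by a power of the logarithm. For a bounded set $X\subseteq\R^2$, let
\[
\kappa(X):=\sup\left\{\alpha\ge0:\ \lambda(N_\delta(X))=O\big((\Lg)^{-\alpha}\big)\text{ as }\delta\to0\right\}.
\]
Call $A\subseteq\R^2$ \emph{tame} if it is bounded and $\kappa(\partial A)>0$. Tame sets are Jordan measurable. The sets in Theorem~\ref{th:L} all have $\kappa(\partial A)=\infty$.

\begin{theorem}\label{th:tame}
Any two tame subsets of $\R^2$ of the same positive area are equidecomposable by orientation-preserving isometries, with tame pieces. If the two sets are Borel, then the pieces can be taken to be Borel as well.
\end{theorem}

For example, the theorem applies to the region under the graph of any positive function on $[0,1]$ with modulus of continuity $O((\Lg)^{-\alpha})$. For another example, a planar Brownian path $X$ run for unit time almost surely has Hausdorff dimension $2$ and satisfies $\kappa(X)=1$ (see~\cite{LeGall}). So every non-empty union of bounded components of $\R^2\setminus X$ can be squared.

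Theorem~\ref{th:tame} follows from a sharp result about the motions that are needed. The \emph{rotation rank} of a group of plane isometries is the torsion-free rank of the abelian group formed by the linear parts of its orientation-preserving elements.

\begin{theorem}\label{th:main}
Let $d\ge1$ be an integer.
\begin{enumerate}[(a)]
\item There is a finitely generated group $\Gamma_d$ of orientation-preserving isometries of $\R^2$, of rotation rank $d$, with the following property. Any bounded sets $A,B$ with $\lambda(A)=\lambda(B)>0$ and $\kappa(\partial A),\kappa(\partial B)>1/d$ are $\Gamma_d$-equidecomposable with tame pieces, which are Borel if $A$ and $B$ are Borel.
\item For every countable group $\Gamma$ of isometries of rotation rank at most $d$, there is a compact set $A$ with $\lambda(A)>0$ and $\kappa(\partial A)\ge1/d$ that is not $\Gamma$-equidecomposable to a square, even with arbitrary pieces.
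\end{enumerate}
\end{theorem}

The logarithmic scale is not an artefact of the proof. A \emph{gauge} is a non-decreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(\delta)\to0$ as $\delta\to0$ and $\omega(\delta)/\delta$ is non-increasing. Let $\mathcal K_\omega$ be the family of compact sets $A\subseteq\R^2$ of positive area with $\lambda(N_\delta(\partial A))=O(\omega(\delta))$ as $\delta\to0$. A group $\Gamma$ \emph{squares} $\mathcal K_\omega$ if every member of $\mathcal K_\omega$ is $\Gamma$-equidecomposable to a square.

\begin{theorem}\label{th:gauge}
Let $\omega$ be a gauge.
\begin{enumerate}[(a)]
\item Some countable group of isometries squares $\mathcal K_\omega$ if and only if $\omega(\delta)=O((\Lg)^{-\alpha})$ for some $\alpha>0$.
\item If some countable group of translations squares $\mathcal K_\omega$, then $\omega(\delta)=O(\delta^\alpha)$ for some $\alpha>0$.
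\item If the group of all isometries squares $\mathcal K_\omega$, then $\omega(\delta)=O((\log\Lg)^{-\alpha})$ for some $\alpha>0$.
\end{enumerate}
\end{theorem}

Thus, when a countable supply of motions is fixed in advance, Laczkovich's hypothesis cannot be improved for translations and ours cannot be improved for isometries. When the motions may be chosen freely for each set, Theorem~\ref{th:tame} and Part~(c) leave a gap of one logarithm, which we do not close.

\subsection{Historical Background}

In $\R^k$ with $k\ge3$ the boundary plays no role. Banach and Tarski~\cite{BT} showed that any two bounded sets with non-empty interior are equidecomposable. Grabowski, M\'ath\'e and Pikhurko~\cite{GMP22} obtained measurable pieces when the sets are measurable and have equal volume. Their proof uses a spectral gap, as does Slutsky's recent solution~\cite{Slutsky} of the Borel Ruziewicz problem.

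The isometry group of the plane is amenable, so no such gap is available. Equidecomposable measurable plane sets have equal area, by a theorem of Banach~\cite{Banach}, and the examples in~\cite{L93,L03} show that there are further obstructions. The positive results quoted above use only translations, and rest on discrepancy estimates for actions of $\Z^d$ on a torus. Criteria stated in terms of such actions were given by Cie\'sla and Sabok~\cite{CS} and by Bowen, Kun and Sabok~\cite{BKS}.

Our proof lies between these two approaches: it uses a spectral gap that closes very slowly as the frequency grows. High-frequency estimates for random walks by isometries were proved by Lindenstrauss and Varj\'u~\cite{LV} in dimension at least $3$. In the plane, the closest work is that of Drogin and Hern\'andez~\cite{DH}, who derive local limit theorems from the values of integer polynomials on the unit circle. Such values are also our starting point.

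\subsection{Some Ideas Behind the Proof of Theorem~\ref{th:main}}

We follow the scheme of Marks and Unger~\cite{MU}, also used in~\cite{MNP}: find a bounded real-valued flow from $A$ to $B$, round it, and turn it into a bijection. Each step needs a different method here.

With $d$ rotations among the generators, words of length $O(L)$ produce about $L^d$ conjugates of each translation. We arrange that these conjugates have a constant spectral gap on all frequencies up to $2^{L^d}$. This is the logarithmic relation between the number of generators and the number of characters that Alon and Roichman~\cite{AR} found for random Cayley graphs, but we obtain it from a bounded number of parameters.

The flow in~\cite{MU} comes from repeated averaging. Here that would take about $L^d$ rounds, which is too many. Instead we solve a nonlinear equation in which the flow along each edge is capped, a discrete relative of total variation regularisation~\cite{ROF}. It leaves an error comparable to the area of the $2^{-L^d}$-neighbourhood of the boundaries, which is $O(L^{-d\alpha})$. Passing from $L$ to $2L$ therefore adds $O(L^{1-d\alpha})$ to the flow along the generators. This is summable over powers of two precisely when $\alpha>1/d$.

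The rounding in~\cite{MU,MNP} uses toast sequences for $\Z^d$, whereas our groups have exponential growth. We avoid toasts by working modulo $1$, where flows need not be bounded. Fractional parts are pushed to infinity along explicit walks, first horizontally and then vertically. This resembles the use of one-ended forests in descriptive combinatorics (see~\cite{BPZ}). Finally, a cancellation argument replaces the Voronoi cells of~\cite{MNP}.

\subsection{Organisation}

Section~\ref{sec:prelim} introduces tame functions and reduces equidecompositions to integer-valued flows. Section~\ref{sec:outline} states the three main lemmas and deduces Theorems~\ref{th:tame} and~\ref{th:main}(a). The lemmas are proved in Sections~\ref{sec:bias}, \ref{sec:real} and~\ref{sec:round}. Section~\ref{sec:lower} contains the counterexamples and completes the proofs of Theorems~\ref{th:main} and~\ref{th:gauge}. The only deep result that we quote is Theorem~\ref{th:Mik}, which is not needed when $d=1$.

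\section{Preliminaries}\label{sec:prelim}

We identify $\R^2$ with $\CC$ and write $\langle\xi,z\rangle:=\operatorname{Re}(\bar\xi z)$. The open disk with centre $x$ and radius $r$ is $D(x,r)$. Functions are defined at every point, and $\|g\|$ is the supremum of $|g|$ over all points. Functions on the torus $\T^2=\R^2/\Z^2$ are regarded as periodic functions on the plane. The average over a finite sequence $T$ is denoted by $\E_{t\in T}$.

Every lemma in Sections~\ref{sec:prelim}--\ref{sec:round} that produces functions or sets from given ones is meant to include the statement that \emph{Borel input gives Borel output}. We comment on this only where it is not immediate.

\subsection{Tame Functions}

For a bounded function $g$ from $\CC$ to $\R$ or to $\R/\Z$, let
\[
\osc(g,\delta):=\int\diam g(D(x,\delta))\,d\lambda(x).
\]
This is an averaged modulus of continuity in the sense of~\cite{SP}. The integrand is lower semicontinuous. For a function on $\T^2$ we integrate over one period. Note that $\osc(\ind_A,\delta)=\lambda(N_\delta(\partial A))$.

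Call $g$ \emph{tame} if it is bounded, has bounded support, and satisfies $\osc(g,\delta)=O((\Lg)^{-\alpha})$ for some $\alpha>0$. A tame function is continuous almost everywhere, hence measurable. Real tame functions are closed under sums, products, isometries of the plane, and composition with Lipschitz functions that vanish at $0$. In particular, an integer-valued tame function is a finite sum of functions $\pm\ind_E$ with $E$ tame.

\begin{lemma}\label{lem:interp}
Let $g$ be bounded with bounded support. Suppose that there are $C,q>1$ and $\alpha>0$ such that
\[
\osc(g,\delta)\le C\big(q^{-m}+C^m(\Lg)^{-\alpha}\big)
\]
for all integers $m\ge1$ and all $0<\delta\le1/2$. Then $g$ is tame.
\end{lemma}

\begin{proof}
For small $\delta$, take the largest $m$ with $C^m\le(\Lg)^{\alpha/2}$. Both terms are then at most a constant times a fixed negative power of $\Lg$.
\end{proof}

\begin{lemma}\label{lem:lift}
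Every tame function $g:\CC\to\R/\Z$ is the reduction modulo $1$ of a real tame function.
\end{lemma}

\begin{proof}
For $c\in(0,1)$, let $g_c(x)$ be the representative of $g(x)$ in $[c-1,c)$. Put $r(x):=\diam g(D(x,\delta))$. The diameter of $g_c(D(x,\delta))$ is at most $1$, and it is at most $2r(x)$ unless $c$ is within distance $r(x)$ of $g(x)$ in $\R/\Z$. So $\osc(g_c,\delta)$ is bounded by a function of $c$ whose integral is at most $4\osc(g,\delta)$.

Let $\delta_j:=\exp(-2^j)$, so that $\osc(g,\delta_j)=O(2^{-\alpha j})$ for some $\alpha>0$. By Markov's inequality and the Borel--Cantelli lemma, almost every $c$ satisfies $\osc(g_c,\delta_j)\le2^{-\alpha j/2}$ for all large $j$. Since $\osc$ is monotone in $\delta$, the function $g_c$ is then tame.
\end{proof}

\subsection{Flows}

For an isometry $\gamma$ and a function $g$, put $\gamma g:=g\circ\gamma^{-1}$ and $\Delta_\gamma g:=g-\gamma g$. We identify a vector $t$ with the translation by $t$ when it is used as a subscript or as a member of a set of isometries. Thus $\Delta_tg(x)=g(x)-g(x-t)$. Telescoping gives
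\begin{equation}\label{eq:word}
\Delta_{s_r\cdots s_1}g=\sum_{j=1}^r\Delta_{s_j}(s_{j-1}\cdots s_1g).
\end{equation}

Let $S$ be a finite set of isometries and let $f:\CC\to\R$. An \emph{$f$-flow along $S$} is a family $(\phi_s)_{s\in S}$ of real functions such that
\[
f=\sum_{s\in S}\Delta_s\phi_s.
\]
One thinks of $\phi_s(x)$ as the amount sent from $x$ to $s(x)$. The flow is \emph{tame}, or \emph{integer-valued}, if every $\phi_s$ is.

\subsection{From Integer-Valued Flows to Equidecompositions}

The second half of the next proof is a concrete form of cancellation in refinement monoids with comparability; compare Ara and Pardo~\cite{AP}.

\begin{lemma}\label{lem:match}
Let $\Gamma$ be a group of isometries that contains a dense set of translations. Let $A$ and $B$ be tame sets of positive area. If there is a tame integer-valued $(\ind_A-\ind_B)$-flow along a finite subset of $\Gamma$, then $A$ and $B$ are $\Gamma$-equidecomposable with tame pieces.
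\end{lemma}

\begin{proof}
Write $X\sim Y$ if $X$ and $Y$ are $\Gamma$-equidecomposable with tame pieces. This equivalence relation on tame sets preserves area and respects finite disjoint unions.

Since $-\Delta_s\ind_E=\Delta_{s^{-1}}\ind_{sE}$, the hypothesis gives finitely many tame sets $E_j$ and elements $\gamma_j\in\Gamma$ with
\[
\ind_A+\sum_j\ind_{\gamma_jE_j}=\ind_B+\sum_j\ind_{E_j}.
\]
Let $C$ be a union of $\Gamma$-images of the sets $E_j$, one for each $j$, that are disjoint from each other and from $A\cup B$. Each atom of the finite algebra generated by $A$, $B$, the $E_j$ and the $\gamma_jE_j$ is counted equally often on the two sides of the identity. Hence $A\sqcup C$ and $B\sqcup C$ split into the same number of $\Gamma$-images of each atom, and
\begin{equation}\label{eq:stable}
A\sqcup C\sim B\sqcup C.
\end{equation}

It remains to cancel $C$. We can cut $C$ into finitely many tame sets of area less than $\lambda(A)/2$ and cancel them one at a time, absorbing the others into $A$ and $B$. So assume that $2\lambda(C)<\lambda(A)$. Let $\varphi:A\sqcup C\to B\sqcup C$ be a bijection witnessing~\eqref{eq:stable}, and put $Z:=A\cap\varphi^{-1}(B)$. Then $Z$ is tame and $\lambda(Z)\ge\lambda(A)-\lambda(C)>\lambda(C)$.

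Choose $\varepsilon>0$ with $(1+\varepsilon)^2\lambda(C)<\lambda(Z)$. By Jordan measurability, for small $h$ there are fewer cells of the grid of mesh $h$ that meet $C$ than cells of the grid of mesh $(1+\varepsilon)h$ that lie in $Z$. Using translations from $\Gamma$, move the former cells into distinct cells of the latter kind. This gives a tame set $C'\subseteq Z$ with $C'\sim C$. Now
\[
(A\setminus Z)\sqcup C'\ \sim\ (A\setminus Z)\sqcup C\ \sim\ (B\setminus\varphi(Z))\sqcup C\ \sim\ (B\setminus\varphi(Z))\sqcup\varphi(C'),
\]
where the middle step is a restriction of $\varphi$. Together with $Z\setminus C'\sim\varphi(Z\setminus C')$, this gives $A\sim B$.
\end{proof}

\section{Proof Outline}\label{sec:outline}

Fix $d\ge1$. Write $[L]:=\{0,\dots,L-1\}$ and $\theta^n:=\theta_1^{n_1}\cdots\theta_d^{n_d}$ for $n\in\Z^d$.

\subsection{The Generators}

The first lemma provides the spectral gap.

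\begin{lemma}\label{lem:bias}
There are multiplicatively independent $\theta_1,\dots,\theta_d\in\CC$ of modulus $1$, vectors $v_1,\dots,v_k\in D(0,1)$ and $c_0>0$ with the following property. For every $L\in\{1,2,4,8,\dots\}$, the sequence $T_L:=(v_j\theta^n:1\le j\le k,\ n\in[L]^d)$ satisfies
\[
\E_{t\in T_L}\sin^2(\pi\langle\xi,t\rangle)\ge c_0\qquad\text{for all $\xi\in\CC$ with }1\le|\xi|\le2^{L^d}.
\]
\end{lemma}

Fix these objects. Let $S_d$ consist of the rotations $z\mapsto\theta_j^{\pm1}z$, the translations by $v_1,\dots,v_k$, and the translations by the vectors in $\{-1,0,1\}^2$. Since
\begin{equation}\label{eq:conj}
z+v_j\theta^n=\theta^n(\theta^{-n}z+v_j),
\end{equation}
the translation by any $t\in T_L$ is a word of length less than $2dL$ in $S_d$.

\subsection{Real-Valued and Integer-Valued Flows}

The other two lemmas construct a flow and round it.

\begin{lemma}\label{lem:real}
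Let $f$ be a real tame function with $\int f\,d\lambda=0$ and $\osc(f,\delta)=O((\Lg)^{-\alpha})$ for some $\alpha>1/d$. Then there is a tame $f$-flow along $S_d$.
\end{lemma}

\begin{lemma}\label{lem:round}
For every finite set $S$ of isometries there is a finite set $V$ of vectors, generating a dense subgroup of $\CC$, such that the following holds. If $f:\CC\to\Z$ has a tame $f$-flow along $S$, then it has a tame integer-valued $f$-flow along $S\cup V$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{th:main}(a) and~\ref{th:tame}]
Let $V$ be given by Lemma~\ref{lem:round} for $S_d$, and let $\Gamma_d$ be generated by $S_d\cup V$. Its rotation rank is $d$. If $A$ and $B$ are as in Theorem~\ref{th:main}(a), then $f:=\ind_A-\ind_B$ satisfies the hypothesis of Lemma~\ref{lem:real}. Lemmas~\ref{lem:real}, \ref{lem:round} and~\ref{lem:match}, applied in turn, give the required equidecomposition. Theorem~\ref{th:tame} follows by taking $d$ large enough.
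\end{proof}

\section{Proof of Lemma~\ref{lem:bias}}\label{sec:bias}

\subsection{Choosing the Rotations}

For a non-zero integer polynomial $P$, let $t(P):=\deg P+\log H(P)$, where $\deg P$ is the total degree and $H(P)$ is the largest absolute value of a coefficient. We use the following theorem, whose case $m=1$ is due to Nesterenko~\cite{Nes}.

\begin{theorem}[Mikhailov~\cite{Mik}]\label{th:Mik}
Let $m\ge1$. For almost every $x\in\R^m$ there is $c>0$ such that $\log|P(x)|\ge-c\,t(P)^{m+1}$ for every non-zero $P\in\Z[X_1,\dots,X_m]$.
\end{theorem}

\begin{lemma}\label{lem:sep}
There are $\theta_1,\dots,\theta_d\in\CC$ of modulus $1$ and $C_0\ge1$ such that
\[
\Big|\sum_{n\in[L]^d}c_n\theta^n\Big|\ge2^{-C_0L^d}
\]
whenever $L\ge1$ and the coefficients $c_n\in\{-1,0,1\}$ are not all zero.
\end{lemma}

\begin{proof}
Put $\theta_1:=(2+i)/(2-i)=(3+4i)/5$. If $d\ge2$, let $(x_2,\dots,x_d)$ satisfy Theorem~\ref{th:Mik} with $m=d-1$, and put $\theta_j:=(1+ix_j)/(1-ix_j)$ for $j\ge2$. Consider
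\[
P:=\sum_{n\in[L]^d}c_n(2+i)^{n_1}(2-i)^{L-n_1}\prod_{j=2}^d(1+iX_j)^{n_j}(1-iX_j)^{L-n_j}.
\]
This polynomial has degree at most $dL$, and its coefficients are Gaussian integers of size $e^{O(L)}$.

The number $\theta_1$ is not an algebraic integer, so it is not a root of any non-zero polynomial with coefficients in $\{-1,0,1\}$. The rational functions $(1+iX_j)/(1-iX_j)$ are algebraically independent over $\CC$. Hence $P\ne0$. Write $P=P_1+iP_2$ with integer polynomials $P_1,P_2$, and apply Theorem~\ref{th:Mik} to one that is non-zero. This gives $|P(x_2,\dots,x_d)|\ge e^{-O(L^d)}$. For $d=1$ we simply have $|P|\ge1$. The lemma follows on dividing by $|2-i|^L\prod_j|1-ix_j|^L=e^{O(L)}$.
\end{proof}

In particular, the numbers $\theta^n$ with $n\in[L]^d$ are distinct for every $L$. So $\theta_1,\dots,\theta_d$ are multiplicatively independent.

\subsection{Choosing the Translations}

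Put $R_L:=2^{C_0L^d}$ and
\[
F_L(\eta):=\E_{n\in[L]^d}\sin^2(\pi\langle\eta,\theta^n\rangle),\qquad\eta\in\CC.
\]
The function $F_L$ is $\pi$-Lipschitz.

\begin{lemma}\label{lem:bad}
If $R\ge R_L$, then $\lambda\{\eta\in D(0,R):F_L(\eta)\le1/4\}\le25R^2(0.9)^{L^d}$.
\end{lemma}

\begin{proof}
Let $M:=L^d$. Let $X:=\sum_{n\in[L]^d}\varepsilon_n\theta^n$, where the $\varepsilon_n$ are independent and equal $1$ with probability $1/4$ and $0$ otherwise. As $1-\frac34y\ge4^{-y}$ on $[0,1]$, we have
\[
\big|\E e^{2\pi i\langle\eta,X\rangle}\big|^2=\prod_n\left(1-\tfrac34\sin^2(\pi\langle\eta,\theta^n\rangle)\right)\ge4^{-MF_L(\eta)}.
\]
Let $X'$ be an independent copy of $X$. By Lemma~\ref{lem:sep}, we have $X=X'$ with probability $(5/8)^M$, and $|X-X'|\ge1/R$ otherwise. The Fej\'er kernel
\[
\Omega(\eta_1+i\eta_2):=\prod_{j=1}^2\left(\frac{\sin(\pi\eta_j/2R)}{\pi\eta_j/2R}\right)^2
\]
is at least $(2/\pi)^4$ on $D(0,R)$. Its Fourier transform equals $4R^2$ at $0$ and vanishes outside $D(0,1/R)$. Therefore
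\[
\int\Omega(\eta)\,\big|\E e^{2\pi i\langle\eta,X\rangle}\big|^2\,d\lambda(\eta)=\E\,\widehat\Omega(X-X')=4R^2(5/8)^M.
\]
On the set in question the integrand is at least $(2/\pi)^42^{-M/2}$. So the area of this set is at most $4(\pi/2)^4R^2(5\sqrt2/8)^M\le25R^2(0.9)^M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bias}]
Fix $k\ge3$ with $(0.9)^k\,4^{C_02^d}\le1/2$. Choose $v_1,\dots,v_k$ independently and uniformly from $D(0,1)$, and put
\[
G_L(\xi):=\E_{t\in T_L}\sin^2(\pi\langle\xi,t\rangle)=\frac1k\sum_{j=1}^kF_L(\xi\bar v_j).
\]
The point $\xi\bar v_j$ is uniform in $D(0,|\xi|)$. So, for fixed $\xi$ with $|\xi|\ge R_L$, Lemma~\ref{lem:bad} shows that the probability that $F_L(\xi\bar v_j)\le1/4$ for every $j$ is at most $8^k(0.9)^{kL^d}$.

The annulus $R_L\le|\xi|\le R_{2L}$ contains a $0.01$-net with $O(4^{C_02^dL^d})$ points. The probability that the event above occurs at some point of the net is $O(2^{-L^d})$. By the Borel--Cantelli lemma and the Lipschitz bound, there is almost surely a power of two $L_0$ such that
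\begin{equation}\label{eq:annulus}
G_L(\xi)\ge\frac1{5k}\qquad\text{whenever }L\ge L_0\text{ and }R_L\le|\xi|\le R_{2L}.
\end{equation}
Also, almost surely $v_1,v_2$ form a basis of $\R^2$ and $v_3=av_1+bv_2$ with $1,a,b$ linearly independent over $\mathbb Q$. Then no $\xi\ne0$ makes all the numbers $\langle\xi,v_j\rangle$ integers. So $G_1$ has a positive minimum $c_1$ on the annulus $1\le|\xi|\le R_{L_0}$. Fix vectors with these properties and put $c_0:=\min\{c_1,1/(5k)\}$.

Let $L$ be a power of two and let $1\le|\xi|\le2^{L^d}\le R_L$. If $\ell$ divides $L$, then tiling $[L]^d$ by translates of $[\ell]^d$ expresses $G_L(\xi)$ as an average of values $G_\ell(\xi\theta^{-n})$, at points of modulus $|\xi|$. If $|\xi|\le R_{L_0}$, take $\ell=1$. Otherwise, take the power of two $\ell$ with $R_\ell<|\xi|\le R_{2\ell}$. It satisfies $L_0\le\ell<L$, so~\eqref{eq:annulus} applies to it. In both cases $G_L(\xi)\ge c_0$.
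\end{proof}

\section{Proof of Lemma~\ref{lem:real}}\label{sec:real}

\subsection{Flattening a Function on the Torus}

Put $C_1:=4/c_0$. The point of the next lemma is that the bound on $\|\phi_t\|$ does not depend on $M$. Its proof uses the principle of Crandall and Tartar~\cite{CT} that maps preserving order and integrals do not increase $L^1$ distances, together with a level set argument in the style of Gromov and Milman~\cite{GM}.

\begin{lemma}\label{lem:flat}
Let $L$ be a power of two and let $M:=L^d$. Let $a>0$, and let $g:\T^2\to[-a,a]$ be measurable with $\int g=0$. Then there are measurable functions $u$ and $\phi_t$, $t\in T_L$, on $\T^2$ such that
\begin{enumerate}[(i)]
\item $g=u+\E_{t\in T_L}\Delta_t\phi_t$, and so $\int u=0$;
\item $\|\phi_t\|\le C_1a$;
\item $\osc(u,\delta)\le\osc(g,\delta)$ and $\osc(\phi_t,\delta)\le96C_1M\osc(g,\delta)$ for all $\delta>0$;
\item $\|u\|\le a/8+\osc(g,96M2^{-M})$.
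\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta:=a/(48M)$ and $\sigma(y):=\max\{-1,\min\{1,y\}\}$. For a bounded measurable function $u$ on $\T^2$, define
\[
\phi^u_t(x):=C_1a\,\sigma\Big(\frac{u(x)-u(x+t)}\eta\Big),\qquad\mathcal Lu:=\E_{t}\Delta_t\phi^u_t.
\]
Since $\sigma$ is odd,
\[
\mathcal Lu(x)=C_1a\,\E_t\left[\sigma\Big(\frac{u(x)-u(x+t)}\eta\Big)+\sigma\Big(\frac{u(x)-u(x-t)}\eta\Big)\right].
\]
Let $b:=2C_1a/\eta$. As $\sigma$ is non-decreasing and $1$-Lipschitz, the map $u\mapsto bu-\mathcal Lu$ preserves the pointwise order. For a bounded measurable function $h$, consider
\[
\Phi_h(u):=\frac{h+bu-\mathcal Lu}{1+b}.
\]
This expression is monotone in both $h$ and $u$, and $\Phi_h(u+c)=\Phi_h(u)+\frac b{1+b}c$ for constants $c$. Hence $\Phi_h$ is a contraction in the norm $\|\cdot\|$. Its fixed point $\mathcal Rh$ is the unique bounded measurable solution of
\[
u+\mathcal Lu=h.
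\]
Being the uniform limit of the iterates $\Phi_h^n(0)$, the function $\mathcal Rh$ is monotone in $h$, and it is Borel if $h$ is. By uniqueness, $\mathcal R$ commutes with translations, with adding constants and with changing sign. Finally, $\int\mathcal Rh=\int h$ because $\int\mathcal Lu=0$.

Take $u:=\mathcal Rg$ and $\phi_t:=\phi_t^u$. Then (i) and (ii) hold. For (iii), let $g^*(x)$ and $g_*(x)$ be the supremum and infimum of $g$ on $D(x,\delta)$. If $|z|<\delta$, then $g_*\le g(\cdot+z)\le g^*$, and so $\mathcal Rg_*\le u(\cdot+z)\le\mathcal Rg^*$. Thus
\[
\osc(u,\delta)\le\int(\mathcal Rg^*-\mathcal Rg_*)=\int(g^*-g_*)=\osc(g,\delta).
\]
The bound for $\phi_t$ follows, as $2C_1a/\eta=96C_1M$. For (iv), we first treat Lipschitz functions.

\begin{claim}
If $h:\T^2\to[-a,a]$ is $2^M\eta$-Lipschitz, then $\|\mathcal Rh-\int h\|\le a/8$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $v:=\mathcal Rh$. By the properties of $\mathcal R$, we have $\|v\|\le a$ and $v$ is $2^M\eta$-Lipschitz. Put $m(s):=\lambda\{x\in\T^2:v(x)>s\}$. We show that
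\begin{equation}\label{eq:halve}
m(s+\eta)\le m(s)/2\qquad\text{whenever }m(s)\le1/2.
\end{equation}
Let $w:=\min\{1,\max\{0,(v-s)/\eta\}\}$. The difference $w(x)-w(x+t)$ lies between $0$ and $\sigma((v(x)-v(x+t))/\eta)$. Hence
\[
C_1a\,\E_t\|\Delta_tw\|_2^2\le\E_t\int\big(w-w(\cdot+t)\big)\phi^v_t=\int w\,\mathcal Lv=\int w\,(h-v)\le2a\,m(s).
\]
By Parseval's identity and Lemma~\ref{lem:bias},
\[
\sum_{0<|\xi|\le2^M}|\widehat w(\xi)|^2\le\frac1{4c_0}\E_t\|\Delta_tw\|_2^2\le\frac{m(s)}8,
\]
where $\xi$ runs over $\Z^2$. The function $w$ is $2^M$-Lipschitz and its gradient vanishes almost everywhere on $\{w=0\}$. So
\[
\sum_{|\xi|>2^M}|\widehat w(\xi)|^2\le\frac{\|\nabla w\|_2^2}{4\pi^24^M}\le\frac{m(s)}{4\pi^2}\le\frac{m(s)}8.
\]
By the Cauchy--Schwarz inequality, $|\widehat w(0)|^2\le m(s)\|w\|_2^2\le\|w\|_2^2/2$. Adding the three estimates gives $\|w\|_2^2\le m(s)/2$. This implies~\eqref{eq:halve}, since $w=1$ where $v>s+\eta$.

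Let $s_0$ be a median of $v$. By~\eqref{eq:halve}, $m(s_0+2M\eta)\le4^{-M}$. If $v(x)\ge s_0+(2M+1)\eta$ at some point $x$, then $v>s_0+2M\eta$ on $D(x,2^{-M})$, which has area $\pi4^{-M}$ in the torus. This is impossible. The same argument applies to $-v$. So the values of $v$ lie in an interval of length $(4M+2)\eta\le a/8$, and this interval contains $\int v=\int h$.
\end{proof}

Now let $\delta:=96M2^{-M}$, so that $2^M\eta\delta=2a$, and put
\[
h(x):=\sup_{y\in\CC}\big(g(y)-2^M\eta\,|x-y|\big).
\]
This function is periodic and $2^M\eta$-Lipschitz, and $g\le h\le g^*\le a$. So $\int h=\int(h-g)\le\osc(g,\delta)$. By the claim, $u\le\mathcal Rh\le a/8+\osc(g,\delta)$. Applying this to $-g$ as well gives (iv).
\end{proof}

\subsection{Summing over Scales}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
Decreasing $\alpha$ if necessary, assume that $p:=d\alpha$ lies in $(1,2]$. Implied constants in this proof may depend on $f$ and $S_d$, but not on $j$, $m$ or $\delta\in(0,1/2]$.

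Let $g_0:=\sum_{z\in\Z^2}f(\cdot+z)$. This is a bounded function on $\T^2$ with integral $0$ and $\osc(g_0,\delta)\le\osc(f,\delta)$. Let $Q:=[0,1)^2$. Then
\[
f-\ind_Qg_0=\sum_{z\in\Z^2}\Delta_{-z}(\ind_{Q+z}f),
\]
with only finitely many non-zero terms. By~\eqref{eq:word}, this function has a tame flow along $S_d$. It remains to find one for $\ind_Qg_0$.

Put $M_j:=2^{jd}$ and $\delta_j:=96M_j2^{-M_j}$ for $j\ge0$. Then $\osc(g_0,\delta_j)=O(M_j^{-\alpha})=O(2^{-pj})$. Choose $a_0>\|g_0\|$ so large that $a_j:=a_02^{-pj}$ is at least $8\osc(g_0,\delta_j)$ for all $j$. We construct functions $g_j$ on $\T^2$ with
\[
\int g_j=0,\qquad\|g_j\|\le a_j,\qquad\osc(g_j,\cdot)\le\osc(g_0,\cdot).
\]
Given $g_j$, apply Lemma~\ref{lem:flat} with $L=2^j$ and $a=a_j$, and let $g_{j+1}$ be the resulting function $u$. Then $\|g_{j+1}\|\le a_j/4\le a_{j+1}$, so the construction continues. We also get functions $\phi_{j,t}$ with
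\[
g_j-g_{j+1}=\E_{t\in T_{2^j}}\Delta_t\phi_{j,t},\qquad\|\phi_{j,t}\|=O(2^{-pj}),\qquad\osc(\phi_{j,t},\delta)=O\big(2^{jd}(\Lg)^{-\alpha}\big).
\]

Next we transfer these flows to the plane. Let $t\in T_{2^j}$, so $|t|<1$. The rectangles $Q_z:=Q\cap(Q+z-t)$ for $z\in\{-1,0,1\}^2$ partition $Q$, and so do their translates $Q_z+t-z$. By periodicity,
\[
\ind_Q\,\Delta_t\phi_{j,t}=\sum_z\Delta_{t-z}(\ind_{Q_z}\phi_{j,t}).
\]
Here $\osc(\ind_{Q_z}\phi_{j,t},\delta)\le\osc(\phi_{j,t},\delta)+O(\delta)$. By~\eqref{eq:conj}, the translation by $t-z$ is a word of length at most $2d\,2^j$ in $S_d$. All but two of its letters are rotations about $0$, and the successive images of $Q$ stay in $D(0,4)$. Expanding by~\eqref{eq:word} and averaging over $t$, we obtain
\[
\ind_Q(g_j-g_{j+1})=\sum_{s\in S_d}\Delta_s\psi_{j,s},
\]
where $\psi_{j,s}$ vanishes outside $D(0,4)$ and
\[
\|\psi_{j,s}\|=O\big(2^{-(p-1)j}\big),\qquad\osc(\psi_{j,s},\delta)=O\big(2^{(d+1)j}(\Lg)^{-\alpha}\big).
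\]
Since $p>1$, the series $\psi_s:=\sum_{j\ge0}\psi_{j,s}$ converges uniformly. Since $\|g_j\|\to0$, the family $(\psi_s)$ is a $\ind_Qg_0$-flow. Using the first bound for $j\ge m$ and the second for $j<m$ gives
\[
\osc(\psi_s,\delta)=O\big(2^{-(p-1)m}+2^{(d+1)m}(\Lg)^{-\alpha}\big).
\]
So $\psi_s$ is tame by Lemma~\ref{lem:interp}.
\end{proof}

\section{Using Walks to Round Flows}\label{sec:round}

\subsection{Flows Modulo One}

Let $W:=\{0\}\cup\{\pm2^{j/7}:0\le j\le6\}\subseteq\R$. We show that every tame function with values in $\R/\Z$ has a tame flow along $W$, given by the same rule on each horizontal line.

\begin{lemma}\label{lem:walk}
For every bounded interval $I\subseteq\R$ there are additive maps $H_w$, $w\in W$, with the following properties. They are defined on the tame functions $g:\CC\to\R/\Z$ that vanish outside $I\times\R$, their values are tame functions $\CC\to\R/\Z$, they commute with vertical translations, and
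\[
g=\sum_{w\in W}\Delta_wH_wg.
\]
\end{lemma}

\begin{proof}
A \emph{walk} is a finite or infinite sequence of reals whose consecutive differences, called \emph{steps}, lie in $W$. Let $\Lambda$ be the additive group generated by $W$. Let $\beta:=2^{1/7}-1$, so that $1/10<\beta<1/9$. We will send an infinite walk from each point of $I$ in such a way that every real number is visited finitely many times in total.

\smallskip\noindent\emph{Short displacements.}
For each $w\in W$, the number $\beta w=2^{1/7}w-w$ is a sum $w_1+w_2+w_3$ of three elements of $W$; for $w=\pm2^{6/7}$ we use $2=1+1$. Fix such representations. Let $P_0(w)$ be the walk $(0,w)$, and let $P_{m+1}(w)$ start at $0$ and take the steps of $P_m(w_1)$, $P_m(w_2)$ and $P_m(w_3)$ in turn. Thus $P_m(w)$ goes from $0$ to $\beta^mw$ in $3^m$ steps.

Let $V_m$ be the set of all points of the walks $P_m(w)$, $w\in W$. Then $|V_m|=O(3^m)$. For $n\ge m$, the walk $P_n(w)$ consists of walks $P_m(w')$ shifted by at most $\sum_{j\ge m}4\beta^j\le5\beta^m$. Define
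\[
U_m:=V_m+[-15\beta^m,15\beta^m],\qquad K:=\bigcap_{m\ge1}U_m.
\]
The set $K$ is compact and contains $0$. Taking $9^{-m}$ comparable to $\delta$ shows that the $\delta$-neighbourhood of $K$ has length $O(\sqrt\delta)$. Also, $U_m-U_m$ has length $O(9^m\beta^m)$, so $K-K$ is null. Fix a real number
\[
c\notin K-K+\Lambda,
\]
and enlarge $I$ so that it contains $K-c$.

\smallskip\noindent\emph{The walks.}
For $x\in I$, define a walk $\Pi(x)$ in stages. Stage $0$ goes from $x$ to $x_0:=x-\lfloor x\rfloor$ by unit steps. Stage $n\ge1$ starts at $x_{n-1}\in[0,\beta^{n-1})$, repeats the steps of $P_n(-1)$ exactly $\lfloor x_{n-1}/\beta^n\rfloor\le9$ times, and ends at a point $x_n\in[0,\beta^n)$. If $\Pi(x)$ is finite, then it ends at $0\in K$.

From the beginning of stage $m\ge1$ onwards, the walk stays in $U_m$, because $\beta^{m-1}+5\beta^m\le15\beta^m$. The earlier stages take at most $C3^m$ steps, where $C$ depends only on $I$. Let $B_m$ be the set of sums of at most $C3^m$ elements of $W$. It is symmetric, and $|B_m|=O(3^{7m})$. We have shown the following.
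\begin{itemize}
\item[$(*)$] Suppose that $x\in I$ and that $\Pi(x)$ is at a point $z\notin U_m$ at time $n$. Then its first $n+1$ steps belong to stages before stage $m$. In particular, $n<C3^m$, and all its points up to time $n$ lie in $z+B_m$.
\end{itemize}

Let $\Pi^*(x)$ follow $\Pi(x)$ until it is first in $K$, if this ever happens. If it happens at the point $p\in K$, continue along $c+\Pi(p-c)$. By the choice of $c$, the walk $\Pi(p-c)$ misses $K$, so it is infinite. Hence $\Pi^*(x)$ is always infinite. All these walks stay in one bounded set.

A \emph{visit} to $z$ is a pair $(x,n)$ such that $x\in I$ and $\Pi^*(x)$ is at $z$ at time $n$. It is \emph{late} if $\Pi^*(x)$ meets $K$ before time $n$, and \emph{early} otherwise. Every point receives finitely many visits, for the following reasons.
\begin{itemize}
\item A point outside $K$ lies outside some $U_m$, so it has finitely many early visits by $(*)$.
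\item An early visit to $p\in K$ is either $(p,0)$ or directly follows an early visit to a point of $(p+W)\setminus K$. So there are finitely many of these.
\item A late visit to $z$ is determined by an early visit to some $p\in K$ and a time at which $\Pi(p-c)$ is at $z-c$. In this situation $z-c\notin K$, so $(*)$ leaves finitely many choices for $p$ and for the time.
\end{itemize}

\smallskip\noindent\emph{The maps.}
For real $z$ and $y$, let
\[
H_wg(z+iy):=\sum g(x+iy),
\]
where the sum is over the visits $(x,n)$ to $z$ after which $\Pi^*(x)$ takes the step $w$. These maps are additive and commute with vertical translations. The quantity $\sum_wH_wg(z+iy)$ is the sum over all visits to $z$, while $\sum_wH_wg(z-w+iy)$ is the sum over those with $n\ge1$. Their difference is $g(z+iy)$, as required.

The function $H_wg$ has bounded support. It is Borel if $g$ is. Indeed, for fixed $b\in\Lambda$ and $n$, the set of $z$ such that $(z-b,n)$ is a visit to $z$ followed by the step $w$ is Borel.

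\smallskip\noindent\emph{Tameness.}
Fix $m\ge1$. Split $I$ into $O(10^m)$ intervals, on each of which the steps of $\Pi(x)$ before stage $m$ do not depend on $x$. Let $E_m$ be the set of their endpoints, and put
\[
Z_m:=U_m\cup(U_m+c)\cup\big((K\cup E_m)+B_m\big).
\]
Let $J$ be an interval disjoint from $Z_m$, and let $z\in J$. There is no late visit to $z$, since otherwise $(*)$ applied to $z-c\notin U_m$ would give $z\in K+B_m$. Moreover, if $\Pi(x)$ is at $z$ at time $n$, then by $(*)$ it has not yet met $K$, so it agrees with $\Pi^*(x)$ up to time $n+1$.

Thus the visits to $z$ are exactly the pairs $(z-b,n)$ such that $z-b\in I$ and the first $n$ steps of $\Pi(z-b)$ sum to $b$. Here $b\in B_m$, and the first $n+1$ steps come before stage $m$. Since $J-b$ misses $E_m$, these steps do not change as $z$ moves in $J$. Consequently, on $J\times\R$ the function $H_wg$ is a fixed sum of translates $g(\cdot-b)$ with $b\in B_m$, each occurring $O(3^m)$ times.

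For $0<\delta\le1/2$, the $\delta$-neighbourhood of $Z_m$ has length $O(3^{-m}+3^{7m}10^m\sqrt\delta)$. Treating separately the points whose real part lies in this neighbourhood, we obtain
\[
\osc(H_wg,\delta)=O\big(3^{-m}+3^{7m}10^m\sqrt\delta+3^{8m}\osc(g,\delta)\big),
\]
uniformly in $m$ and $\delta$. So $H_wg$ is tame by Lemma~\ref{lem:interp}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

Lemmas~\ref{lem:walk} and~\ref{lem:lift} give the following statement.
\begin{itemize}
\item[$(**)$] For every real tame function $\phi$ there are real tame functions $\chi_w$, $w\in W$, such that $\phi-\sum_w\Delta_w\chi_w$ is integer-valued.
\end{itemize}
Write $s'$ for the linear part of an isometry $s$. Let $X\subseteq\R$ consist of $W$ and the horizontal components of the vectors $s'(w)$, for $s\in S$ and $w\in W$. Let $Y\subseteq i\R$ consist of $iW$ and the vertical components of these vectors. The set $V:=X\cup Y$ generates a dense subgroup of $\CC$. Let $(\phi_s)_{s\in S}$ be a tame $f$-flow, where $f$ is integer-valued. We modify it in three steps.

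First, use $(**)$ to write $\phi_s=\psi_s+\sum_w\Delta_w\chi_{s,w}$, with all functions tame and $\psi_s$ integer-valued. We have
\[
\Delta_s\Delta_w\chi=\Delta_w\chi-\Delta_{s'(w)}(s\chi).
\]
Splitting $s'(w)$ into its two components by~\eqref{eq:word}, we find real tame functions $p_x$ and $q_y$ with
\begin{equation}\label{eq:xy}
f-\sum_{s\in S}\Delta_s\psi_s=\sum_{x\in X}\Delta_xp_x+\sum_{y\in Y}\Delta_yq_y.
\end{equation}
The left-hand side is integer-valued. It suffices to make every $p_x$ and $q_y$ integer-valued while keeping~\eqref{eq:xy}.

Second, apply $(**)$ to each $q_y$, obtaining functions $\chi'_{y,w}$. Make the replacements
\[
q_y\mapsto q_y-\sum_{w\in W}\Delta_w\chi'_{y,w}\quad(y\in Y),\qquad p_w\mapsto p_w+\sum_{y\in Y}\Delta_y\chi'_{y,w}\quad(w\in W).
\]
These preserve~\eqref{eq:xy}, because translations commute. Every $q_y$ is now integer-valued. So the reductions $\bar p_x$ of the new functions $p_x$ modulo $1$ satisfy
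\begin{equation}\label{eq:closed}
\sum_{x\in X}\Delta_x\bar p_x=0.
\end{equation}

Third, take a horizontal strip that contains the supports of all $p_x$. Lemma~\ref{lem:walk}, with the coordinates exchanged, gives additive maps $H'_w$ for this strip that commute with horizontal translations and satisfy $\sum_w\Delta_{iw}H'_wg=g$. Let $\chi''_{x,w}$ be a real tame lift of $H'_w\bar p_x$. Make the replacements
\[
p_x\mapsto p_x-\sum_{w\in W}\Delta_{iw}\chi''_{x,w}\quad(x\in X),\qquad q_{iw}\mapsto q_{iw}+\sum_{x\in X}\Delta_x\chi''_{x,w}\quad(w\in W).
\]
Again~\eqref{eq:xy} is preserved, and every $p_x$ becomes integer-valued. By~\eqref{eq:closed}, the change in $q_{iw}$ reduces modulo $1$ to
\[
\sum_{x\in X}\Delta_xH'_w\bar p_x=H'_w\Big(\sum_{x\in X}\Delta_x\bar p_x\Big)=0.
\]
So every $q_y$ remains integer-valued. This proves Lemma~\ref{lem:round}.\qed

\section{Sets That Cannot Be Squared}\label{sec:lower}

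The examples in this section are quantitative relatives of those of Laczkovich~\cite{L93,L03}. The obstruction is that an almost invariant finite configuration of points can be placed so as to meet the set far too often.

\subsection{Almost Invariant Measures}

The following is the standard construction of F\o lner sets in wreath products (see~\cite{Erschler}), adapted to plane isometries.

\begin{lemma}\label{lem:folner}
Let $S$ be a finite set of isometries that generates a group of rotation rank $d\ge0$. There is a constant $C_S$ such that, for every integer $L\ge2$, some probability measure $\mu=\mu_{S,L}$ supported on at most $L^{C_SL^d}$ isometries satisfies
\[
\sum_{s\in S}\sum_\gamma|\mu(\gamma)-\mu(s\gamma)|\le C_S/L.
\]
\end{lemma}

\begin{proof}
Write $s(z)=s'(z)+t_s$ with $s'$ linear, and let $H$ be generated by the maps $s'$. Its rotations form a subgroup of index at most $2$, isomorphic to $F\times\Z^d$ with $F$ finite. Let $H_L$ be the set $F\times\{-L,\dots,L\}^d$, together with its image under multiplication by one fixed reflection if $H$ contains reflections. Conjugation by a reflection inverts every rotation. Hence $|H_L|=O(L^d)$ and $|s'H_L\mathbin\triangle H_L|=O(|H_L|/L)$ for $s\in S$.

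Choose $h\in H_L$ and integers $n_{s,h_1}\in[L]$, for $s\in S$ and $h_1\in H_L$, uniformly and independently. Let $\mu$ be the law of the isometry
\[
\gamma(z):=h(z+w),\qquad\text{where }w:=\sum_{s\in S}\sum_{h_1\in H_L}n_{s,h_1}h_1^{-1}(t_s).
\]
Its support has at most $|H_L|L^{|S||H_L|}$ elements. We have $s\gamma(z)=s'h\big(z+w+(s'h)^{-1}(t_s)\big)$. The laws of $h$ and $s'h$ are at $\ell^1$-distance $O(1/L)$. When $s'h\in H_L$, adding $(s'h)^{-1}(t_s)$ to $w$ increases one coefficient by $1$, which changes the law of $w$ by at most $2/L$. So the laws of $\gamma$ and $s\gamma$ are at $\ell^1$-distance $O(1/L)$.
\end{proof}

\subsection{The Construction}

\begin{lemma}\label{lem:lower}
Let $\omega$ be a gauge and let $\Gamma$ be a group of isometries. Then $\Gamma$ does not square $\mathcal K_\omega$ in either of the following cases.
\begin{enumerate}[(I)]
\item The group $\Gamma$ is countable and, whenever $d$ is the rotation rank of a finitely generated subgroup of $\Gamma$,
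\begin{equation}\label{eq:star}
\liminf_{\delta\to0}\frac{\omega(\delta)^{-d}\log(1/\omega(\delta))}{\log(1/\delta)}=0.
\end{equation}
\item There is no $\alpha>0$ with $\omega(\delta)=O((\log\Lg)^{-\alpha})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will choose $\delta_1>\delta_2>\cdots$ inductively. Put $r_0:=1$ and
\[
r_j:=\omega(\delta_j)^{1/2},\qquad\eta_j:=r_j^3,\qquad L_j:=\lceil j/r_j^2\rceil,\qquad O_j:=D(4r_j,r_j).
\]
Say that a set $E$ \emph{$j$-captures} a finite set $F$ of isometries if, for every $x\in\CC$, there is $x'$ with $|x-x'|\le\eta_j$ such that $\gamma(x')\in E$ for all $\gamma\in F$ with $\gamma(x)\in O_j$.

We construct sets $E_j\subseteq D(4r_j,2r_j)$, where $E_j$ is a union of $n_j$ closed disks and $0<\lambda(E_j)\le r_j^2$, so that
\begin{equation}\label{eq:choices}
r_j\le r_{j-1}/10,\qquad r_j(n_1+\dots+n_{j-1})\le1/j,\qquad n_1+\dots+n_j\le\omega(\delta_j)/\delta_j,
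\end{equation}
and so that the following holds.
\begin{itemize}
\item[$(\dagger)$] For every finite $S\subseteq\Gamma$ there are infinitely many $j$ such that $E_j$ $j$-captures the support of $\mu_{S,L_j}$.
\end{itemize}
For~\eqref{eq:choices}, it suffices to show that at step $j$ there are arbitrarily small choices of $\delta_j$ with
\begin{equation}\label{eq:third}
\max\{n_j,\,1/\omega(\delta_j)\}\le\delta_j^{-1/3}.
\end{equation}
In describing step $j$, we drop the subscript from $r_j$, $\eta_j$ and $L_j$, and put $D':=D(4r,3r/2)$.

\smallskip\noindent\emph{Case (I).}
List the finite subsets of $\Gamma$ so that each occurs infinitely often. Let $S$ be the $j$-th set, let $d$ be the rotation rank of the group that it generates, and let $F$ be the support of $\mu_{S,L}$. Let $E_j$ consist of sufficiently small disks centred at the points of $D'\cap\bigcup_{\gamma\in F}\gamma(\eta\Z^2)$. Taking $x'$ to be a point of $\eta\Z^2$ nearest to $x$ shows that $E_j$ $j$-captures $F$. As $n_j=O(|F|\eta^{-2})$, Lemma~\ref{lem:folner} gives
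\[
\log n_j=O\big(\omega(\delta_j)^{-d}\log(1/\omega(\delta_j))\big),
\]
with a constant that depends on $j$ but not on $\delta_j$. So~\eqref{eq:star} gives~\eqref{eq:third}.

\smallskip\noindent\emph{Case (II).}
Put $N:=\lceil\exp(L^j)\rceil$ and $q:=1/(100N)$. For $1\le l\le N$, the \emph{disks of level $l$} are the closed disks of radius $\eta q^l$ centred at the points of $D'\cap\frac12\eta q^{l-1}\Z^2$. Their total area is at most $64\pi q^2r^2$. Let $E_j$ be the union of the disks of all levels, so that $\lambda(E_j)\le r^2$.

This set $j$-captures every set $\{\gamma_1,\dots,\gamma_N\}$ of isometries. To see this, given $x$, construct nested closed disks $D_0\supseteq\dots\supseteq D_N$, where $D_l$ has radius $\eta q^l$ and $D_0$ has centre $x$. If $\gamma_l(x)\in O_j$, then $\gamma_l(D_{l-1})$ lies in $D'$ and contains a disk of level $l$; let $D_l$ be the preimage of that disk. Otherwise, choose $D_l\subseteq D_{l-1}$ arbitrarily. Any $x'\in D_N$ is as required. For fixed $S$, the support of $\mu_{S,L_j}$ has at most $\exp(L_j^j)$ elements once $j$ is large, so $(\dagger)$ holds.

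For small $\delta_j$ we have $n_j\le64N\eta^{-2}q^{-2N}\le\exp(N^2)$. By assumption, there are arbitrarily small $\delta_j$ with $\omega(\delta_j)\ge(\log\log(1/\delta_j))^{-1/(2j)}$. For these, $L^j\le(2j)^j(\log\log(1/\delta_j))^{1/2}$. Hence $N^2=o(\log(1/\delta_j))$ as $\delta_j\to0$ with $j$ fixed, and~\eqref{eq:third} follows.

\smallskip\noindent\emph{The boundary.}
In both cases, let $A:=\{0\}\cup\bigcup_jE_j$. This is a compact subset of $D(0,1)$ of positive area. Let $\delta_{j+1}\le\delta<\delta_j$. By~\eqref{eq:choices}, the $\delta$-neighbourhoods of the circles bounding the disks of $E_1,\dots,E_j$ have total area $O(\delta\,\omega(\delta_j)/\delta_j)$. The rest of $\partial A$ lies in $D(0,6r_{j+1})$, whose $\delta$-neighbourhood has area $O(\omega(\delta_{j+1})+\delta^2)$. Both quantities are $O(\omega(\delta))$ because $\omega$ is a gauge. So $A\in\mathcal K_\omega$.

\smallskip\noindent\emph{The obstruction.}
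Suppose that $A=\bigsqcup_{s\in S}A_s$ and that $B=\bigsqcup_{s\in S}s(A_s)$ is a square, where $S\subseteq\Gamma$ is finite. By Banach's theorem~\cite{Banach}, $\lambda(B)=\lambda(A)$. Take $j$ as in $(\dagger)$ and let $\mu:=\mu_{S,L_j}$. For every $x'\in\CC$,
\begin{equation}\label{eq:count}
\sum_\gamma\mu(\gamma)\,(\ind_A-\ind_B)(\gamma(x'))=\sum_{s\in S}\sum_\gamma\big(\mu(\gamma)-\mu(s\gamma)\big)\ind_{A_s}(\gamma(x')).
\end{equation}
Let $A^-$ be the set of centres of closed disks of radius $\eta_j$ contained in $A$, and let $B^+$ be the closed $\eta_j$-neighbourhood of $B$. Given $x$, apply~\eqref{eq:count} at the point $x'$ from the definition of capturing. This gives
\[
\sum_\gamma\mu(\gamma)\,(\ind_{A^-\cup O_j}-\ind_{B^+})(\gamma(x))\le\sum_{s\in S}\sum_\gamma|\mu(\gamma)-\mu(s\gamma)|\,\ind_{D(0,2)}(\gamma(x)).
\]
The pieces $A_s$ no longer appear, so we may integrate over $x$ to obtain
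\begin{equation}\label{eq:contra}
\lambda(A^-\cup O_j)-\lambda(B^+)\le4\pi C_S/L_j\le4\pi C_Sr_j^2/j.
\end{equation}

On the other hand, $O_j$ is disjoint from $E_1\cup\dots\cup E_{j-1}$. This union has area at least $\lambda(A)-2r_j^2$. By~\eqref{eq:choices}, the part of it outside $A^-$ has area at most $2\pi\eta_j(n_1+\dots+n_{j-1})=o(r_j^2)$ as $j\to\infty$. Also, $\lambda(B^+)=\lambda(A)+O(r_j^3)$. So the left-hand side of~\eqref{eq:contra} is at least $(\pi-2-o(1))r_j^2$. This is a contradiction for large $j$.
\end{proof}

\subsection{Proofs of the Remaining Theorems}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
Let $\omega(\delta):=(\log\Lg)^2(\Lg)^{-1/d}$ for all sufficiently small $\delta$, and extend it by a constant to a gauge. It satisfies~\eqref{eq:star} for $d$ and for all smaller ranks. Every $A\in\mathcal K_\omega$ has $\kappa(\partial A)\ge1/d$. So Lemma~\ref{lem:lower} gives the required set.
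\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gauge}]
If $\omega(\delta)=O((\Lg)^{-\alpha})$ and $d>1/\alpha$, then $\Gamma_d$ squares $\mathcal K_\omega$ by Theorem~\ref{th:main}(a). If there is no such $\alpha>0$, then for each $d\ge0$ there are arbitrarily small $\delta$ with $\omega(\delta)\ge(\Lg)^{-1/(d+1)}$. So~\eqref{eq:star} holds for every $d$, and Case~(I) of Lemma~\ref{lem:lower} applies to every countable group. This proves Part~(a).

A group of translations has rotation rank $0$. For $d=0$, condition~\eqref{eq:star} holds unless $\omega(\delta)=O(\delta^\alpha)$ for some $\alpha>0$. This proves Part~(b). Part~(c) is Case~(II) of Lemma~\ref{lem:lower}.
\end{proof}

\end{document}
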